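# The rank zero converse at every prime for modular forms of higher weight and for unitary groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a newform of even weight $k\ge4$ and trivial character. We prove that, for every prime $p$, the Bloch–Kato Selmer group of $f$ vanishes if and only if $L(f,k/2)\neq0$. More generally, consider a conjugate self-dual regular cuspidal representation of $\mathrm{GL}_n$ over an imaginary quadratic field. Under two conditions that are automatic in sufficiently regular weight, we show that vanishing of the central $L$-value produces a Selmer class. There is no hypothesis on $p$, on the local representation at $p$, or on the residual representation.

## 1. Introduction

Fix a prime $p$ and identify $\mathbb C$ with $\overline{\mathbb Q}_p$ by an arbitrary isomorphism. Let $F$ be $\mathbb Q$ or an imaginary quadratic field, with complex conjugation $c$.

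Call a cuspidal representation $\Pi$ of $\mathrm{GL}_n(\mathbb A_F)$ *regular symplectic* if $\Pi^c\simeq\Pi^\vee$ and its archimedean parameter restricts to $\bigoplus_j(z/\bar z)^{\lambda_j}$ on $\mathbb C^\times$, with *weights* $\lambda_1>\dots>\lambda_n$ in $\frac12+\mathbb Z$. Such a $\Pi$ has a root number $\varepsilon(\Pi)=\pm1$ and a $p$-adic Galois representation $V_\Pi$ with $L(V_\Pi,s)=L(s+\frac12,\Pi)$. The Bloch–Kato conjecture predicts

$$L(\tfrac12,\Pi)=0\ \Longrightarrow\ H^1_f(F,V_\Pi)\neq0.\tag{$*$}$$

### Previous results

* **Characters.** Hernandez [He] proves $(*)$ for $n=1$, sign $+1$ and $p$ unramified in $F$, following Bellaïche–Chenevier [BC1] for sign $-1$. The CM case is also accessible by Iwasawa theory (Rubin; Burungale–Tian [BT1]).
* **Elliptic curves.** OpenAI has announced the converse over $\mathbb Q$ at every prime [OA]. See [BT2] for $p=2$ and [No] for odd $p$.
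* **Newforms of higher weight.** Skinner–Urban [SU1] treat ordinary forms of sign $-1$. See [Pa] for further results from Saito–Kurokawa lifts. For sign $+1$, $(*)$ follows from known cases of the main conjecture [SU3, FW, CLW]. These require $p$ odd and hypotheses on the residual representation or the level.
* **Higher rank.** Bellaïche–Chenevier [BC2] treat sign $-1$. Skinner–Urban [SU2] outline a proof for both signs, with two classes for sign $+1$. Both works need $p$ split in $F$, finite slope at $p$, and restrictions on the weights and on ramification at non-split primes. Mundy [Mu] gives a method for removing the last restriction away from $2p$.

### New results

Say that $\Pi$ is *hyperbolic* at a prime $\ell$ not split in $F$ (any prime, if $F=\mathbb Q$) if the parameter of $\Pi_\ell$ has the form $\tau\oplus\tau^{c\vee}$. Consider two conditions, neither of which involves $p$.

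**(H1)** If $\varepsilon(\Pi)=-1$, then $\frac12$ and $-\frac12$ are not both weights.

**(H2)** At least one of the following holds.

1. $\Pi$ fails to be hyperbolic at some non-split prime.
2. $F\neq\mathbb Q$ and $4\mid n$; or $F=\mathbb Q$ and $n\equiv0,6\pmod 8$.
3. For some odd $j$ there is $\mu\in\frac12+\mathbb Z$ with $\lambda_j>\mu>\lambda_{j+1}$, such that (H1) remains true after adjoining $\mu$ to the weights ($\pm\mu$ if $F=\mathbb Q$).

For $F\ne\mathbb Q$, (H2) is automatic unless $n\equiv2\pmod4$. If $F\neq\mathbb Q$ or $n\ge4$, both conditions hold whenever all the gaps $\lambda_j-\lambda_{j+1}$ are at least $3$.

**Theorem A.** *Let $\Pi$ be regular symplectic, satisfying (H1) and (H2), with $L(\frac12,\Pi)=0$.*

*(a) If $F$ is imaginary quadratic, then $H^1_f(F,V_\Pi)\ne0$ for every prime $p$.*

*(b) If $F=\mathbb Q$, then $H^1_f(\mathbb Q,V_\Pi)\neq0$ for every $p$ at which $\Pi$ is hyperbolic, in particular for every $p$ at which $\Pi$ is unramified.*

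In (a), $p$ may be $2$, may be inert or ramified in $F$, and $\Pi$ may be supercuspidal above $p$.

**Theorem B.** *Let $f$ be a newform of even weight $k\geq4$, trivial character and any level. Let $V_f$ be the self-dual twist of its $p$-adic representation, for any prime $p$. Then*
$$H^1_f(\mathbb Q,V_f)=0\iff L(f,k/2)\neq0 .$$
*The same holds for $k=2$ if $f$ has sign $+1$ and is square-integrable at some finite prime.*

The implication $\Leftarrow$ is Kato's theorem. The implication $\Rightarrow$ is what we prove.

**Corollary C.** *Let $f$ be a non-CM newform of even weight $k\ge4$ and trivial character. Then $(*)$ holds over $\mathbb Q$ for every odd symmetric power of $f$ and every $p$ not dividing the level.*

We construct one Selmer class. We do not bound the Selmer rank below by the order of vanishing.

The proofs use the endoscopic classification [Ar, Mok, AGIKMS]. Its last outstanding input was the twisted weighted fundamental lemma, a proof of which is given in the preprint [HD].

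### Method

We use Ribet's method in the form developed in [SU1, BC1]. As in [He], the vanishing of the $L$-value enters through the cuspidality of a non-tempered holomorphic form. There are two main new points.

First, we *pad* $\Pi$ with summands whose Selmer groups vanish by Kato's theorem. In the unitary case, enough padding makes the holomorphic form finite slope for a compact operator, whatever $\Pi_p$ is (§3).

Second, we prove an approximation theorem for such forms, valid at every $p$ and every level (§4). It combines Coleman's multiplication by a Hasse invariant [Co] with Scholze's substitutes for the Hasse invariant [Sch]. The approximating forms are classical by a density argument, without analytic continuation.

All local Selmer conditions are then read off from a single exponent of a Jacquet module. For a related use of Jacquet modules away from $p$, see [Mu].

## 2. Results used

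Uniformizers correspond to geometric Frobenius elements. We write $\nu$ for the normalized absolute value character and $|\cdot|$ for the absolute value of $\overline{\mathbb Q}_p$. Put $F_\ell=F\otimes\mathbb Q_\ell$, with norm $\mathrm{Nm}$ to $\mathbb Q_\ell$. Local parameters are viewed as Weil–Deligne representations with monodromy $\mathcal N$.

**(G) Galois representations** [BLGGT, Theorem 2.1.1; Car]. Let $\Pi\simeq\Pi^{c\vee}$ be cuspidal, with regular infinitesimal character having entries in $s+\mathbb Z$, where $s\in\frac12\mathbb Z$. Then $\Pi$ is tempered, and there is a semisimple Galois representation $V(\Pi\nu^s)$ with the following properties. It is de Rham above $p$, with Hodge–Tate weights given by the infinitesimal character of $\Pi\nu^s$. At every finite place its Frobenius-semisimple Weil–Deligne representation is the parameter of $\Pi\nu^s$.

We put $V_\Pi=V(\Pi\nu^{1/2})$. By temperedness, $1$ is never a Frobenius eigenvalue on $\ker\mathcal N$ for $V_\Pi$.

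**(K) Kato** [Ka, Theorem 14.2]. If a newform $g$ of even weight and trivial character has nonzero central value, then $H^1_f(\mathbb Q,V_g)=0$.

**(W) Waldspurger** [Wa; FH]. If such a newform has sign $+1$, then infinitely many quadratic twists, trivial at any given finite set of places, have nonzero central value.

**Groups.** If $F\neq\mathbb Q$, then $D$ is a hermitian space and $G=\mathrm U(W)$, with $W$ skew-hermitian of even dimension. If $F=\mathbb Q$, then $D$ is a quadratic space of odd dimension and discriminant $1$, and $G=\mathrm{Mp}(W)$. An additive character is fixed. It identifies genuine representations of the covers of general linear groups with ordinary ones. The symbols $\times$ and $\rtimes$ denote normalized induction.

**(L) Local classification** [Ar; Mok; CZ; GS]. For a tempered parameter $\phi$, let $A_\phi$ be the $\mathbb F_2$-vector space on its distinct irreducible (conjugate-)symplectic summands. A (conjugate-)symplectic summand $\phi'$ defines an element $e(\phi')\in A_\phi$ by its multiplicities. This element is zero exactly when $\phi'$ is hyperbolic.

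Characters $\eta$ of $A_\phi$ index the representations with parameter $\phi$ of the groups $\mathrm U(D_v)$ or $\mathrm{SO}(D_v)$, and $\eta(e(\phi))$ is the sign $\epsilon(D_v)$ of the space. Parameters for $\mathrm{Mp}$ are defined by theta lifting. If $\phi=\tau\oplus\phi_0\oplus\tau^{c\vee}$, every member of the packet is a summand of some $\tau\rtimes\sigma_0$.

**(A) Global classification** [CZ; GI2; Is; Sh]. A cuspidal representation $\pi$ of one of these groups has an Arthur parameter $\boxplus_j\Pi_j[d_j]$. The parameter has the same infinitesimal character as $\pi$. It is unramified, with the same Satake parameter as $\pi$, wherever the data are unramified. (For $\mathrm{Mp}$, apply [Sh] to the stable range theta lift used in [GI2].)

If the parameter $\phi$ is generic, meaning that all $d_j=1$, then each $\pi_v$ has parameter $\phi_v$. For $\mathrm U(D)$ and $\mathrm{SO}(D)$, a family $(\eta_v)$ gives an automorphic representation exactly when $\prod_v\eta_v(e(\Pi_{j,v}))=1$ for every $j$. Regular symplectic representations are (conjugate-)symplectic in the sense of this classification.

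A *leading exponent* of a representation of $G(\mathbb Q_\ell)$ is a character of $F_\ell^\times$ occurring in its normalized Jacquet module along the stabilizer of an isotropic $F_\ell$-line.

**Lemma 2.1.** *Let $\beta$ be a leading exponent of an irreducible representation $\pi$ of $G(\mathbb Q_\ell)$. If $G=\mathrm{Mp}$, assume $\beta\neq\nu^{1/2}$. Then, for each $v\mid\ell$, the character $\beta_v$ occurs in $\ker\mathcal N$ on the $L$-parameter of $\pi$ at $v$.*

*Proof.* First consider a unitary or odd orthogonal group. Suppose $\pi$ is square-integrable and $\beta=\beta_0\nu^x$ with $\beta_0$ unitary. Then $\beta_0\otimes S_{2x+1}$ is a Jordan block of $\pi$, that is, a summand of its parameter ([MT, Lemma 3.6]; see also [Mu, §3]). The kernel of $\mathcal N$ on this summand is $\beta$. For essentially square-integrable representations of general linear groups, the same statement is Zelevinsky's formula for the Jacquet module.

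In general, $\pi$ is a subquotient of $\delta_1\times\dots\times\delta_r\rtimes\pi_0$ with all factors essentially square-integrable, and its parameter is the sum of those of the $\delta_j$, the $\delta_j^{c\vee}$ and $\pi_0$. By the geometric lemma, a leading exponent comes from one of these. The same argument applies at split primes.

For $\mathrm{Mp}(W)$, the theta lift to the orthogonal group of dimension $\dim W+1$ has the same parameter. By Kudla's filtration it also has leading exponent $\beta$, unless $\beta=\nu^{1/2}$ [AG, §5]. ∎

## 3. A holomorphic cusp form

**Proposition 3.1.** *Under the hypotheses of Theorem A, there are regular symplectic $\Pi_1,\dots,\Pi_r$ with $H^1_f(F,V_{\Pi_j})=0$, a group $G$ of real rank $d\geq1$, and a cuspidal representation $\pi$ of $G$, with the following properties. Put $\phi=\Pi\boxplus\Pi_1\boxplus\dots\boxplus\Pi_r$.*

1. *$\pi_\infty$ is a holomorphic lowest weight module, and $\pi$ has parameter $\phi\boxplus1[2]$.*
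2. *For every prime $\ell$, $\pi_\ell$ embeds in $\nu^{-1/2}\rtimes\sigma'_\ell$ for some irreducible $\sigma'_\ell$.*
3. *$\pi_p$ embeds in $\nu^{-1/2}\times\tau\rtimes\sigma_0$, with $\tau$ an irreducible representation of $\mathrm{GL}_{d-1}(F_p)$ and $\sigma_0$ irreducible.*

*Proof.* **Step 1: a supply of summands.**

Let $F\neq\mathbb Q$. We claim that there is a conjugate-symplectic Hecke character $\chi$ with any prescribed weight, any prescribed conjugate-symplectic components at finitely many non-split primes, and $L(\frac12,\chi)\neq0$.

Such characters form a torsor under the dual of $\mathrm U(1)(\mathbb Q)\backslash \mathrm U(1)(\mathbb A)$. The compact group $\prod_{v\text{ non-split}}\mathrm U(1)(\mathbb Q_v)$ embeds in this quotient. So we can prescribe all non-split components, almost all of them unramified.

Compute root numbers with an additive character of $\mathbb A_F/(F+\mathbb A_{\mathbb Q})$. Split primes then contribute $1$, and both signs occur at an odd inert prime [GGP]. We can therefore arrange $\varepsilon(\chi)=+1$. Applying (W) to the newform attached to $\chi$ proves the claim. By (K) and Shapiro's lemma, $H^1_f(F,V_\chi)=0$.

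Let $F=\mathbb Q$. For any even weight and any large prime $q$ there is a newform of that weight and level $q$. By (W), a quadratic twist unramified at $p$ and $q$ has nonzero central value. This twist is unramified at $p$ and special at $q$, and its Selmer group vanishes by (K).

**Step 2: the choice of $\phi$.**

If (H2.1) and (H2.2) both fail, add one summand from Step 1 with the weight $\mu$ of (H2.3). If $F=\mathbb Q$, take $\mu>0$ by symmetry, and add nothing else.

If $F\neq\mathbb Q$, also add one character of very negative weight. Let $b\geq1$ be the resulting number of negative weights. Then add at least $2b+4$ characters of distinct, very positive weights, so that the total dimension is even. If $p$ is not split, give these last characters the same component at $p$.

In both cases, attach to each added summand $\Pi_j$ its own non-split prime $q_j$, at which $\Pi_j$ is ramified and all other summands are unramified. Take the $q_j$ distinct from $p$ and from a prime witnessing (H2.1), if there is one.

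Let $N=\dim\phi$. The weights $\Lambda_1>\dots>\Lambda_N$ of $\phi$ are distinct. We have $\varepsilon(\phi)=\varepsilon(\Pi)$ and $L(\frac12,\phi)=0$, and $\phi$ satisfies (H1).

**Step 3: descent to a definite group.**

Let $a_1,a_2,\dots$ be the basis of $A_{\phi_\infty}$, ordered by decreasing weight. The character $\eta_\infty$ attached to the compact form satisfies $\eta_\infty(a_j+a_{j+1})=-1$. If $F=\mathbb Q$, it also satisfies $\eta_\infty(a_{N/2})=-1$ [GP, §12; Ich, §5].

We choose the finite $\eta_\ell$ to satisfy the condition in (A), first for the summand $\Pi$. Under (H2.1), some $e(\Pi_\ell)$ is nonzero, so this is possible. Otherwise $n$ is even and we need $\eta_\infty(e(\Pi_\infty))=1$. Without the inserted weight $\mu$, this sign is
$$(-1)^{n/2}\quad(F\neq\mathbb Q),\qquad(-1)^{1+2+\dots+n/2}\quad(F=\mathbb Q).$$
It equals $+1$ exactly under (H2.2). Inserting $\mu$ below an odd number of the $\lambda_j$ reverses it. So the condition for $\Pi$ holds in all cases.

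The condition for $\Pi_j$ can then be met by the choice of $\eta_{q_j}$, without affecting the others. The product of all these conditions says that the local spaces come from a global one.

We obtain a definite space $D$ and an everywhere tempered automorphic representation $\sigma$ of $\mathrm U(D)$ or $\mathrm{SO}(D)$ with parameter $\phi$. Here $\dim D$ is $N$ or $N+1$ respectively.

**Step 4: local theta lifts for $F\neq\mathbb Q$.**

Use trivial splitting characters. Let $a=N-b$ be the number of positive weights. At each finite $v$, there is a unique $N$-dimensional space $W_{0,v}$ to which $\sigma_v$ lifts. The lift $\sigma_v'$ has parameter $\phi_v$, and
$$\epsilon(D_v)\,\epsilon(W_{0,v})=\varepsilon(\phi_v),\tag{3.1}$$
with root numbers as in Step 1 [GI1, §4].

At infinity, let $P+Q=N+2e$ with $e\in\{0,1\}$. By [KV], $\sigma_\infty$ lifts to $\mathrm U(P,Q)$ exactly when its highest weight, decreased by $(P-Q)/2$ in each entry, has at most $P$ positive and at most $Q$ negative entries. Equivalently,
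$$\#\{j:\Lambda_j\geq\tfrac12-e\}\leq P,\qquad\#\{j:\Lambda_j\leq e-\tfrac12\}\leq Q.\tag{3.2}$$
The lift is a lowest weight module.

For $e=0$, (3.2) forces signature $(a,b)$. With this choice of $W_{0,\infty}$, both sides of (3.1) equal $(-1)^b$. Hence the $W_{0,v}$ come from a global space exactly when $\varepsilon(\phi)=+1$.

Let $W_\ell$ be the sum of $W_{0,\ell}$ and a hyperbolic plane. If $\varepsilon(\phi)=+1$, take $(P,Q)=(a+1,b+1)$. If $\varepsilon(\phi)=-1$, take whichever of $(a+2,b)$ and $(a,b+2)$ satisfies (3.2); by (H1), at least one does.

In both cases these local spaces come from a global $W$, and all local lifts to $G=\mathrm U(W)$ are nonzero. The real rank is $d=Q$, with $1\leq d\leq b+2$.

**Step 4′: local theta lifts for $F=\mathbb Q$.**

Write $N=2m$. Exactly one extension $\sigma_v^+$ of $\sigma_v$ to $\mathrm O(D_v)$ lifts to $\mathrm{Mp}_{2m}$. For finite $v$, the element $-1$ acts on it by $\epsilon(D_v)\varepsilon(\phi_v)$, and the lift $\sigma'_v$ has parameter $\phi_v$ [GS].

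At infinity, a representation lifts to $\mathrm{Mp}_{2g}$ exactly when its Young diagram has at most $g$ rows [KV]. We choose the additive character so that the lifts are holomorphic. Let $(x_j)$ be the highest weight of $\sigma_\infty$, so that $x_j=\Lambda_j-(m-j+\frac12)$. Then $-1$ acts on $\sigma_\infty^+$ by
$$(-1)^{\sum x_j}=(-1)^{m(m+1)/2}\prod_{j\leq m}(-1)^{\Lambda_j+1/2}=\epsilon(D_\infty)\varepsilon(\phi_\infty).$$

Thus $\bigotimes\sigma_v^+$ is automorphic if $\varepsilon(\phi)=+1$. If $\varepsilon(\phi)=-1$, it becomes automorphic after twisting by $\det$ at infinity. In that case (H1) gives $x_m>0$, so the twisted diagram has $m+1$ rows.

Call this automorphic extension $\sigma$. All its local lifts to $G=\mathrm{Mp}_{N+2}$ are nonzero, and $d=m+1$.

**Step 5: the global lift.**

Let $\pi$ be the theta lift of $\sigma$ to $G$. We claim that the lifts to the smaller groups of the Witt tower vanish.

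If $\varepsilon(\phi)=-1$, they vanish at infinity. Suppose $\varepsilon(\phi)=+1$. The lifts in dimension less than $N$ vanish because the unramified components of $\sigma$ are tempered. The lift in dimension $N$ vanishes by the Rallis inner product formula, because $L(\frac12,\phi)=0$ [Ya; GQT, §1.7].

By the tower property, $\pi$ is cuspidal. By [GQT, Theorem 1.2], its inner products are multiples of $L(\frac32,\phi)\neq0$ by normalized local zeta integrals. At a finite place these integrals are not identically zero, because the local lift is nonzero [GQT, §11]. At infinity they are integrals of matrix coefficients over a compact group, so the same holds by Schur orthogonality.

Thus $\pi\neq0$, and $\pi$ is the tensor product of the local lifts. For finite $\ell$, the lift $\pi_\ell$ is the Langlands quotient of $\nu^{1/2}\rtimes\sigma'_\ell$ ([AG, Theorem 4.3]; [Mi] at split primes). This proves (1) and (2).

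It remains to prove (3). If $F=\mathbb Q$, then $\phi_p$ is hyperbolic, and (L) gives $\sigma'_p\subset\tau\rtimes1$. If $F\neq\mathbb Q$, then $\phi_p$ contains at least $2(d-1)$ characters, which are equal when $p$ is not split. So $\sigma'_p\subset\tau\rtimes\sigma_0$, with $\tau$ a unitary principal series of $\mathrm{GL}_{d-1}(F_p)$. Now (3) follows from (2). ∎

## 4. Approximation by forms of large weight

Let $\pi$ be as in Proposition 3.1. Let $S$ be a finite set of primes containing $2$, $3$, $p$ and all primes at which any of the data ramify.

**Theorem 4.1.** *There are a finite extension $L/\mathbb Q_p$, a constant $C$, integers $\kappa_i\to\infty$, and cuspidal representations $\pi_i$ of $G$ unramified outside $S$, such that the following hold.*

*(a) The infinitesimal character of $\pi_i$ is regular. Each of its entries lies in $\frac12+\mathbb Z$, within $C$ of $\kappa_i$ or of $-\kappa_i$.*

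*(b) At each prime outside $S$, the Satake polynomials of $\pi_i$ have coefficients in $L$ and converge $p$-adically to those of $\pi$.*

*(c) For $\ell\in S$, $\pi_{i,\ell}$ has a leading exponent $\nu^{-1/2}b_{i,\ell}$, with $b_{i,\ell}:F_\ell^\times\to L^\times$ unramified. Pointwise and $p$-adically,*
$$b_{i,\ell}\to1\quad(\ell\neq p),\qquad b_{i,p}\,\mathrm{Nm}^{\kappa_i}\to1.$$

*Proof.* **Step 1: Hecke operators.**

For $\ell\in S\smallsetminus\{p\}$, use the parabolic subgroup in Proposition 3.1(2), and put $T_\ell=F_\ell^\times$. At $p$, use the parabolic subgroup in (3). Let $T_p=F_p^\times\times F_p^\times$ be the centre of $\mathrm{GL}_1\times\mathrm{GL}_{d-1}$, omitting the second factor if $d=1$.

Let $T_\ell^+$ consist of the elements with integral eigenvalues on the Lie algebra of the unipotent radical. For $\mathrm{Mp}$, take inverse images in the cover; they are commutative. Put $t=(p^2,p)\in T_p^+$.

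Take a level $\mathcal K$ that is hyperspecial outside $S$. For $\ell\in S$, let $\mathcal K_\ell$ be a sufficiently small principal congruence subgroup for a lattice adapted to the Levi subgroup. We may shrink $\mathcal K_p$ further below.

The operators $[\mathcal K_\ell z\mathcal K_\ell]$, for $z\in T_\ell^+$, multiply as the $z$ do. Their systems of nonzero eigenvalues on an admissible representation are the characters $\delta^{-1/2}\theta$. Here $\delta$ is the modulus character, and $\theta$ runs over the characters of $T_\ell$ on the invariants of the corresponding level in the normalized Jacquet module [Cas, §4.1]. The proof given there applies equally to the double cover.

Let $\mathbb T$ be the commutative algebra generated by the $[\mathcal K\gamma\mathcal K]$ for
$$\gamma\in\Delta=G(\mathbb A_f^S)\times\prod_{\ell\in S}T^+_\ell .$$

Let $X$ be the minimal compactification of the locally symmetric variety of level $\mathcal K$, and $\omega$ its ample Hodge line bundle. Let $\varrho$ be the lowest $K_\infty$-type of $\pi_\infty$. There is a torsion-free coherent sheaf $\mathcal S$ on $X$ such that
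$$S_\kappa=H^0(X,\mathcal S\otimes\omega^\kappa)$$
is the space of holomorphic cusp forms of weight $\varrho\otimes\omega^\kappa$. Hecke operators act by pullback and trace along finite correspondences.

The variety and the sheaves are defined over a number field. So are the Hecke operators, up to square roots of rational numbers. See [Ha], and [Shi], which includes half-integral weight. Since $\mathbb Q_p$ has only finitely many quadratic extensions, everything is defined over one finite extension $L/\mathbb Q_p$. We enlarge $L$ finitely many times below.

By Proposition 3.1, $\pi$ contains a $\mathbb T$-eigenform $f\in S_0$. Its eigenvalues on each $T_\ell^+$ are $\delta^{-1/2}\theta_\ell$, where $\theta_\ell$ restricts to $\nu^{-1/2}$ on the first factor $F_\ell^\times$.

**Step 2: Hodge–Tate coordinates.**

Regard $W$ as a symplectic space over $\mathbb Q$, of dimension $2g$, with a self-dual lattice stable under $\mathcal K$. Then $X$ maps to a minimally compactified Siegel variety. Let $X_\infty$ be the inverse limit of the sets $X(\mathbb C_p)$ as $\mathcal K_p$ shrinks. We use two results of Scholze.

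* [Sch, Theorem 3.3.18]. The Hodge–Tate map gives sections $s_y$ of $\omega$ on $X_\infty$, linear in $y\in\bigwedge^g(W\otimes_{\mathbb Q}L)$ and without common zero. They are invariant under the prime-to-$p$ Hecke action, and $\gamma s_y=s_{\gamma y}$ for $\gamma\in G(\mathbb Q_p)$. We norm $\omega$ so that $\max_{y\text{ integral}}|s_y|=1$.
* [Sch, Lemma 2.1.1 and the proof of Theorem 4.3.1]. Fix $e$. For small $\mathcal K_p$, the $s_y$ with $y$ integral define sections modulo $p^e$ of an ample line bundle on a projective formal model at finite level. By Serre vanishing, for all large $k$, each monomial of degree $k$ in them is everywhere within $|p^e|$ of an element of $H^0(X,\omega^k)$.

If $F=\mathbb Q$, put $E=\bigwedge^g(W\otimes L)$. If $F\neq\mathbb Q$, the Hodge–Tate map is $F$-linear. So $y\mapsto s_y$ factors through the summand $E=\bigwedge^PW_\tau\otimes\bigwedge^QW_{\bar\tau}$, for a suitable labelling $\tau,\bar\tau$ of the embeddings of $F$ in $L$.

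Choose a $T_p$-eigenbasis $y_0,\dots,y_u$ of $E$, with characters $c_0,\dots,c_u$, and put $s_j=s_{y_j}$. On $W\otimes L$ if $F=\mathbb Q$, and on each of $W_\tau$ and $W_{\bar\tau}$ otherwise, $t$ has exactly $d$ eigenvalues of absolute value less than $1$ and exactly $d$ of absolute value greater than $1$. Since $d=g$ in the first case and $d=Q$ in the second, $t$ has a unique largest eigenvalue on $E$, and it is simple. This is where we use that $d$ is the real rank.

We number the basis so that
$$c_0(z_1,z_2)=\mathrm{Nm}(z_1z_2^{d-1})^{-1},\qquad|c_j|\leq|c_0|\text{ on }T_p^+,\qquad|c_j(t)|\leq|p\,c_0(t)|\quad(j\geq1).$$
Therefore the set
$$Y_\infty(e)=\{x\in X_\infty:|s_j(x)|\leq|p^es_0(x)|\text{ for all }j\geq1\}$$
is stable under $\Delta$, and $t$ maps it into $Y_\infty(e+1)$.

This set meets the preimage of every connected component of $X$. Indeed, that preimage is stable under $\mathrm{SU}(W)(\mathbb Q_p)$ or $\mathrm{Sp}(W)(\mathbb Q_p)$, by strong approximation. This group is Zariski dense in a group acting transitively on the flag variety. So it moves any point into $\{s_0\neq0\}$. A power of $t$, which lies in the same group, then moves the point into $Y_\infty(e)$.

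**Step 3: a Hasse invariant.**

Choose a basis $w_0,w_1,\dots$ of the integral lattice in $\bigwedge^g(W\otimes L)$ such that only $w_0$ has nonzero $y_0$-coordinate. Scale $y_0$ so that this coordinate is $1$, and scale the other $y_j$ to be integral.

Then $s_{w_0}-s_0$ and the $s_{w_l}$ for $l\geq1$ are linear combinations of $s_1,\dots,s_u$. Fix $e\geq1$ such that $p^{e-1}$ times each coefficient is integral.

Shrink $\mathcal K_p$ and take a large $k$ divisible by $2(p-1)$. Choose sections $H,A_l,B_j\in H^0(X,\omega^k)$, for $l,j\geq1$, within $|p^{e+1}|$ of
$$s_{w_0}^k,\qquad s_{w_l}^k,\qquad s_js_{w_0}^{k-1}$$
respectively. The sections $H$ and $A_l$ have no common zero, and $\omega$ is ample. So the functions $A_l/H$ and $p^{-e}B_j/H$ define a finite map from $X[1/H]$ to an affine space.

Let $Y$ and $Y'$ be the preimages of the closed polydiscs of radii $1$ and $|p|$. On the preimage of $Y$ in $X_\infty$ we have $|H|=|s_{w_0}|=1$. The choice of $e$ and of the approximations now gives:

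* the preimage of $Y$ in $X_\infty$ is $Y_\infty(e)$;
* $Y_\infty(e+1)$ maps into $Y'$;
* $|H/s_0^k-1|\leq|p|$ on $Y_\infty(e)$.

Put $\mathcal B=\mathcal S(Y)$, a Banach space over $L$. Since the map to affine space is finite, the restriction $\mathcal B\to\mathcal S(Y')$ is compact. For the same reason,
$$\Gamma(X[1/H],\mathcal S)=\bigcup_{j\geq0}H^{-j}S_{kj}\quad\text{is dense in }\mathcal B.\tag{4.1}$$
This union is increasing. It injects into $\mathcal B$ because $Y$ meets every component of $X$.

For $\gamma\in\Delta$, let $p_1,p_2$ be the two maps of the Hecke correspondence. By Step 2, $p_2(p_1^{-1}Y)\subset Y$. On $p_1^{-1}Y$, the function
$$u_\gamma=c_0(\gamma_p)^{-k}\,p_2^*H/p_1^*H$$
satisfies $|u_\gamma-1|\leq|p|$.

For each $j\geq0$, define an action of $\mathbb T$ on $\mathcal B$ by
$$T_{\gamma,j}(h)=c_0(\gamma_p)^{-kj}H^{-j}\,[\mathcal K\gamma\mathcal K](H^jh)=\mathrm{Tr}_{p_1}(u_\gamma^j\,p_2^*h).\tag{4.2}$$
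This action preserves $H^{-j}S_{kj}$. As $j$ runs through $p,p^2,p^3,\dots$, we have $u_\gamma^j\to1$, so $T_{\gamma,j}\to T_{\gamma,0}$ in operator norm.

The operator $U_j=T_{t,j}$ is compact, because it factors through $\mathcal S(Y')$.

**Step 4: classical eigenforms.**

The $U_0$-eigenvalue of $f$ is nonzero. Let $\mathsf e_0$ be the Riesz projector onto its generalized eigenspace. It has finite rank and is a limit of polynomials in $U_0$ [Se, §7].

Renorm $\mathcal B$ so that $\|\mathsf e_0\|=1$, and choose a polynomial $R$ with $\|R(U_0)-\mathsf e_0\|\leq|p|$. For $j$ a large power of $p$, the operator $x=R(U_j)$ satisfies the same inequality. Hence $\|x\|\leq1$ and $\|x^2-x\|\leq|p|$.

It follows that $\mathsf e_j=\lim_m x^{p^m}$ exists and is an idempotent. It commutes with every $T_{\gamma,j}$, and
$$\|\mathsf e_j-\mathsf e_0\|\leq\|R(U_j)-R(U_0)\|\to0.$$
In particular, $\mathsf e_j$ and $\mathsf e_0$ have the same rank.

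By (4.1), there are elements $h_1,\dots,h_r$ of a single space $H^{-j_0}S_{kj_0}$ such that the $\mathsf e_0h_l$ form a basis of $\mathsf e_0\mathcal B$. For $j$ a large power of $p$, the $\mathsf e_jh_l$ then form a basis of $\mathsf e_j\mathcal B$.

For $j\geq j_0$, the $h_l$ lie in $H^{-j}S_{kj}$. This space is finite-dimensional and $U_j$-stable, so it is $\mathsf e_j$-stable. Therefore
$$\mathsf e_j\mathcal B\subset H^{-j}S_{kj}.$$
In other words, *every element of $\mathsf e_j\mathcal B$ is a classical cusp form.*

In the bases $(\mathsf e_jh_l)$, the matrix of each $T_{\gamma,j}$ converges to that of $T_{\gamma,0}$. All eigenvalues lie in the compositum of the extensions of $L$ of degree at most $r$, which is finite over $L$.

The algebra $\mathbb T$ is countably generated. So, along a subsequence, each of the $r$ systems of eigenvalues on $\mathsf e_j\mathcal B$ converges. Taking traces and using linear independence of characters, we see that the limits are the systems on $\mathsf e_0\mathcal B$. One of these is the system of $f$.

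We obtain eigenforms $f_i\in S_{\kappa_i}$, with $\kappa_i=kj_i$, whose eigenvalues normalized as in (4.2) converge to those of $f$. Let $\pi_i$ be a cuspidal representation onto which $f_i$ projects nontrivially. Assertion (b) is then clear.

Twisting by $\omega^{\kappa}$ shifts the two blocks of the infinitesimal character by $\kappa$ and $-\kappa$. The entries within a block are distinct because $\varrho$ is dominant. This gives (a) for large $i$.

For large $i$, the eigenvalues of $f_i$ on $T_\ell^+$ are nonzero. By Step 1 they come from a character of $T_\ell$ in the Jacquet module of $\pi_{i,\ell}$. Its restriction to the first factor is a leading exponent $\nu^{-1/2}b_{i,\ell}$. The limits in (c) follow, since $c_0(z,1)=\mathrm{Nm}(z)^{-1}$.

On units, $\mathrm{Nm}^{\kappa_i}\to1$ at $p$, while each $b_{i,\ell}$ factors through a fixed finite quotient. So $b_{i,\ell}$ is unramified for large $i$. ∎

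## 5. The Galois representations of the approximating forms

Let $\psi_i=\boxplus_j\Pi_{ij}[d_{ij}]$ be the parameter of $\pi_i$. By (A), (G) and Theorem 4.1(a), we can define
$$\rho_i=\bigoplus_j\ \bigoplus_{l=0}^{d_{ij}-1}V(\Pi_{ij}\,\nu^{d_{ij}/2-l}).$$
This is a semisimple representation of $\Gamma=G_{F,S}$. Its constituents are pure, of weight bounded independently of $i$. After increasing $C$ to a suitable integer, its Hodge–Tate weights lie in $[-\kappa_i-C,\kappa_i+C]$.

By Theorem 4.1(b) and Chebotarev's theorem, the traces of $\rho_i$ lie in $L$. So its irreducible constituents are defined over extensions of bounded degree. After enlarging $L$, they are all defined over $L$.

By the Hermite–Minkowski theorem, $\mathrm{Hom}_{\rm cont}(\Gamma,\mathrm{GL}_m(\mathcal O_L))$ is compact for uniform convergence. We pass to a subsequence along which the constituents have constant dimensions and, in suitable bases, converge. By Theorem 4.1(b), the limit of $\rho_i$ has semisimplification
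$$\rho_0=L\oplus L(1)\oplus V_\phi,\qquad V_\phi=V_\Pi\oplus\bigoplus_jV_{\Pi_j}.$$
We may assume that the constituents of $\rho_0$ are absolutely irreducible. The three displayed summands have weights $0$, $-2$ and $-1$. In particular, the trivial character occurs exactly once.

**Lemma 5.1.** *Along a subsequence, for each place $v$ above $S$, the character $b_{i,v}$ occurs in $\ker\mathcal N$ on the Weil–Deligne representation of $\rho_i$ at $v$.*

*Proof.* By Theorem 4.1(c), $b_{i,v}\neq\nu$ for large $i$. If $\psi_i$ is generic, the claim follows from (A), (G) and Lemma 2.1.

Suppose instead that all $\psi_i$ are non-generic, of the same shape. Let $\xi_i$ be the sum of the terms of $\rho_i$ with $l\geq1$. Both $\xi_i$ and $\xi_i(1)$ are summands of $\rho_i$. Comparing weights in the limit shows that $\dim\xi_i=1$. Thus $\psi_i=\phi_i'\boxplus\chi_i[2]$, with $\phi'_i$ generic and $\chi_i$ a (conjugate-)orthogonal character.

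If $F=\mathbb Q$, then $\chi_i$ is quadratic. The infinitesimal character then contains $\frac12$, contradicting Theorem 4.1(a).

Let $F\neq\mathbb Q$. The function
$$L^S(s,\pi_i\times\chi_i^{-1})=L^S(s,\phi_i'\chi_i^{-1})\,\zeta_F^S(s+\tfrac12)\,\zeta_F^S(s-\tfrac12)$$
has a pole at $s=\frac32$. By [JW, §3], $\pi_i$ has a nonzero theta lift, with splitting character $\chi_i$, to a unitary group of even dimension at most $N$.

Take the first occurrence, which is cuspidal. By the unramified correspondence and the temperedness of $\phi_i'$, its dimension is exactly $N$ and its parameter is a twist of $\phi'_i$. By (A) and (G), its local components are tempered.

By [AG, Theorems 4.3 and 4.5] and [Mi], the $L$-parameter of $\pi_{i}$ at $v$ is therefore
$$\phi'_{i,v}\oplus\chi_{i,v}\nu^{1/2}\oplus\chi_{i,v}\nu^{-1/2}\qquad\text{or}\qquad\phi'_{i,v}\oplus(\chi_{i,v}\otimes S_2).$$
The first of these, twisted by $\nu^{1/2}$, is the Weil–Deligne representation of $\rho_i$. The kernel of $\mathcal N$ on the second embeds in its kernel on the first. Lemma 2.1 completes the proof. ∎

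## 6. Proof of Theorem A

For a representation $r$ of $\Gamma$ and a place $v$ above $S$, put
$$I_v(r)=\begin{cases}r^{G_{F_v}}&\text{if }v\nmid p,\\ D_{\rm cris}(r|_{G_{F_v}})^{\varphi=1}&\text{if }v\mid p.\end{cases}$$
This functor is left exact, and $I_v(L)=L$. By (G), it vanishes on every nontrivial constituent of $\rho_0$.

**Lemma 6.1.** *Let $r_i:\Gamma\to\mathrm{GL}_m(\mathcal O_L)$ be a model of a constituent of $\rho_i$, and suppose $r_i\to r$. If $b_{i,v}$ occurs in $\ker\mathcal N$ for $r_i$ for all $i$, then $I_v(r)\neq0$.*

*Proof.* Let $v\nmid p$. Then $r_i$ has a line on which $G_{F_v}$ acts by $b_{i,v}$. A subsequence of these lines converges to a line fixed by $G_{F_v}$.

Let $v\mid p$, and put $h_i=\kappa_i+C$. The module $D_{\rm cris}(r_i)$ has a rank one $\varphi$-submodule corresponding to $b_{i,v}$. By [Be], $D_{\rm cris}(r_i)$ is the module of cyclotomic invariants of $D_{\rm rig}(r_i)[1/\mathsf t]$, where $\mathsf t$ is Fontaine's period. The bound on the Hodge–Tate weights gives $\mathsf t^{h_i}D_{\rm cris}(r_i)\subset D_{\rm rig}(r_i)$.

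We use the notation of [KPX, §6.2] for rank one $(\varphi,\Gamma)$-modules, in which $\mathsf t\mathcal R=\mathcal R(\mathrm{Nm})$. We get a nonzero map
$$\mathcal R(\delta_i)\to D_{\rm rig}(r_i),\qquad\delta_i=b_{i,v}\,\mathrm{Nm}^{h_i}.$$
By Theorem 4.1(c), $\delta_i\to\mathrm{Nm}^C$.

For large $i$, the pairs $(r_i|_{G_{F_v}},\delta_i)$ and their limit lie in one affinoid in the product of a framed deformation space and the character variety of $F_v^\times$. On this affinoid, the cohomology of the universal module $D_{\rm rig}(r)(\delta^{-1})$ is computed by a complex of finite projective modules in degrees $0,1,2$, compatibly with base change [KPX, Theorems 4.4.3 and 4.4.5]. So the locus where $H^0$ of the fibre is nonzero is closed.

Hence there is a nonzero map $\mathsf t^C\mathcal R\to D_{\rm rig}(r)$. Inverting $\mathsf t$ gives $D_{\rm cris}(r)^{\varphi=1}\neq0$. ∎

From now on, let $r_i$ be the irreducible constituent of $\rho_i$ whose limit contains the trivial character, and put $m=\dim r_i$.

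**All the $b_{i,v}$ occur in $r_i$.** By Lemma 5.1, along a subsequence, $b_{i,v}$ occurs in $\ker\mathcal N$ for one fixed sequence of constituents. By Lemma 6.1, $I_v$ is nonzero on the limit of that sequence. So the limit contains the trivial character, and the sequence is $(r_i)$.

**We have $m\geq2$.** Otherwise $r_i$ comes from an algebraic Hecke character of bounded weight, whose components above $p$ are the $b_{i,v}$. Apply the product formula to $p\in F^\times$. The finite places away from $p$ contribute roots of unity, and infinity contributes a bounded power of $p$. So $b_{i,p}(p)$ has bounded valuation. This contradicts $b_{i,p}(p)\,p^{[F:\mathbb Q]\kappa_i}\to1$.

**Choice of lattices.** By the density theorem, some $a\in L[\Gamma]$ acts on $\rho_0$ as the projector onto the trivial summand. The characteristic polynomial of $r_i(a)$ tends to $X^{m-1}(X-1)$. So $r_i(a)$ has an eigenvector $w_i$ over $L$ whose eigenvalue tends to $1$.

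Since $r_i$ is irreducible, $\mathcal O_L[\Gamma]w_i$ is a lattice. Write $r_i$ in a basis of this lattice, and pass to a subsequence with $(r_i,w_i)\to(r,w)$. Then $r(a)w=w$. By Nakayama's lemma, $w$ generates $r$. Consequently every nonzero quotient of $r$ has the trivial character as a constituent.

**The extension.** View $r$ as a representation over $L$, and let $R$ be a maximal proper subrepresentation. Then $r/R=L$. Moreover $R$ is nonzero, since $m\geq2$, and has no trivial constituent.

Let $R'$ be a maximal proper subrepresentation of $R$, and put $Z=R/R'$. The extension
$$0\to Z\to r/R'\to L\to0\tag{6.1}$$
does not split, because $Z$ is not a quotient of $r$.

Let $v$ lie above $S$. By Lemma 6.1, $I_v(r)\neq0$, whereas $I_v(R)=0$. So $I_v(r)\to I_v(L)=L$ is surjective, and therefore so is $I_v(r/R')\to L$.

For $v\nmid p$, this says that (6.1) splits at $v$. For $v\mid p$, it says that the class of (6.1) dies in $H^1(F_v,Z\otimes B_{\rm cris})$. The class is also unramified outside $S$. Thus
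$$H^1_f(F,Z)\neq0 .$$

Finally, $Z$ is a direct summand of $L(1)$, of some $V_{\Pi_j}$, or of $V_\Pi$. By Kummer theory, $H^1_f(F,L(1))=\mathcal O_F^\times\otimes L=0$. By Proposition 3.1, $H^1_f(F,V_{\Pi_j})=0$. So $Z$ is a direct summand of $V_\Pi$, and $H^1_f(F,V_\Pi)\neq0$. ∎

## 7. Proofs of Theorem B and Corollary C

*Proof of Theorem B.* By (K), it suffices to assume $L(f,k/2)=0$ and construct a Selmer class. The representation $\pi_f$ has weights $\pm\frac{k-1}2$.

Suppose first that $k\geq4$, $\varepsilon(f)=+1$ and $\pi_{f,p}$ is a principal series. Then $\pi_f$ is hyperbolic at $p$. Condition (H1) is empty, and (H2.3) holds with $\mu=\frac12$. So Theorem A(b) applies.

In the remaining cases, either $\varepsilon(f)=-1$ or some $\pi_{f,\ell}$ is square-integrable. For a quadratic character $\eta$ we have
$$\frac{\varepsilon(f\otimes\eta)}{\varepsilon(f)}=\prod_v\eta_v(-1)\frac{\varepsilon(\pi_{f,v}\otimes\eta_v)}{\varepsilon(\pi_{f,v})}.$$
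The local factor is $1$ for a principal series, and it is $-1$ at infinity when $\eta$ is odd. It takes both values when $\pi_{f,\ell}$ is square-integrable [Wa]. So some odd $\eta$ has $\varepsilon(f\otimes\eta)=+1$.

By (W), there is an imaginary quadratic field $F$ with $L(f\otimes\eta_F,k/2)\neq0$ for which the base change $\Pi$ of $\pi_f$ is cuspidal. Then $L(\frac12,\Pi)=0$ and $\varepsilon(\Pi)=\varepsilon(f)$.

If $k\geq4$, then (H1) holds, and so does (H2.3) with $\mu=\frac12$. If $k=2$, then $\varepsilon(\Pi)=+1$ by assumption, so (H1) is empty. Moreover (H2.1) holds. Otherwise, in the normalization of §3, all finite local root numbers would be $1$, while the one at infinity is $-1$.

Theorem A(a) now gives
$$0\neq H^1_f(F,V_f)=H^1_f(\mathbb Q,V_f)\oplus H^1_f(\mathbb Q,V_f\otimes\eta_F).$$
The second summand vanishes by (K). ∎

*Proof of Corollary C.* The first power is covered by Theorem B. For $m\geq2$, the representation $\mathrm{Sym}^{2m-1}\pi_f$ is cuspidal automorphic [NT]. It is regular symplectic and unramified at $p$, and all gaps between its weights equal $k-1\geq3$. Apply Theorem A(b). ∎
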